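# Singular characteristics of Hamilton–Jacobi equations: persistence, uniqueness and branching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strict singular characteristics continue the classical characteristics of a convex Hamilton–Jacobi equation after they meet the singular set. We answer the two basic questions about them. First, for every $C^3$ Hamiltonian with $H_{pp}>0$, a characteristic that is singular at one time is singular at all later times. Second, characteristics are unique forward in time in space dimension $n\le2$, and for stationary equations when $n\le3$. Both bounds on $n$ are sharp: for every smooth non-quadratic Tonelli Hamiltonian $H(p)$ in dimension $n\ge3$, some $C_c^\infty$ initial datum produces a characteristic that branches. The same construction shows that, in a smooth strongly convex normed space of finite dimension at least three, gradient flows of convex functions are unique only if the norm is Euclidean.

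## 1. Introduction

Cannarsa and Cardaliaguet [7] proved semiconcavity for eikonal equations. One of their stated motives is that semiconcavity gives criteria for the propagation of singularities. This paper concerns the curves along which singularities propagate. Do they stay singular forever, and do they form a flow?

### Setting

Write $X=(t,x)\in\mathcal O\subset\mathbb R^{1+n}$, $P=(q,p)$ and $F(X,P)=q+H(X,p)$. Let $u$ be locally semiconcave with linear modulus on the open set $\mathcal O$, and suppose that
$$u_t+H(t,x,D_xu)=0\quad\text{a.e.}$$
For such functions this is equivalent to being a viscosity solution. The problem is *stationary* if $u$ and $H$ do not depend on $t$. We assume one of the following.

* **(T)** $H\in C^3$ and $H_{pp}>0$.
* **(E)** The problem is stationary and $H=\frac12(\mathcal H(x,p)^2-1)$, with $\mathcal H$ positively 1-homogeneous in $p$. For $p\ne0$, $\mathcal H$ is positive and $C^3$, and $H_{pp}>0$.

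Case (E) is the eikonal equation $\mathcal H(x,Du)=1$.

A *strict characteristic*, also called a strict singular or broken characteristic, is a locally Lipschitz curve with
$$\dot x(t)\in H_p\big(t,x(t),D_x^+u(t,x(t))\big)\quad\text{for a.e. }t. \tag{1.1}$$
Here $D^+_xu$ is the projection of the superdifferential $D^+u$ to the $p$ variables. Let $P^\#(X)$ be the unique minimizer of $F(X,\cdot)$ on $D^+u(X)$, and put
$$e(X)=-F(X,P^\#(X))\ge0 .$$
Then $e(X)>0$ exactly when $X$ is *singular*, that is, when $u$ is not differentiable at $X$.

### Previous results

Albano and Cannarsa [2] proved local propagation along generalized characteristics, which are defined by (1.1) with a convex hull on the right. Strict characteristics were developed by Bogaevsky [5], Cannarsa–Yu [15], Strömberg [19] and Khanin–Sobolevski [16]; the last paper discusses the uniqueness problem. Their existence and stability in general are due to Cannarsa, Cheng, Hong and Wang [11].

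*Persistence* was known for Hamiltonians quadratic in $p$ [1, 3, 13]. For general $H$, it is proved in [11] that some strict characteristic from a cut point is singular on an open dense set of times. Persistence at all times is stated there as an open problem. Cut points, which may be points of differentiability, are known to persist [11, 12]. Singularities also propagate globally along a different family of curves, the intrinsic characteristics [8, 10]. A propagation result for contact equations is announced, without a statement, in [6].

*Uniqueness* was known for $n=1$, for $H$ quadratic in $p$ [5, 15], and for stationary problems in the plane [9]; see the discussion in [11].

### New results

**Theorem A (persistence).** *Assume (T) or (E). For each compact $\mathcal K\subset\mathcal O$ there is $\kappa$ such that every strict characteristic $X(t)=(t,x(t))$ in $\mathcal K$ satisfies*
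$$e(X(t'))\ge \exp(-\kappa(t'-t))\,e(X(t))\qquad(t\le t').$$
*In particular, a strict characteristic that is singular at one time is singular at all later times.*

**Theorem B (uniqueness).** *Assume (T) or (E). Suppose that $n\le2$, or that the problem is stationary and $n\le3$. Then two strict characteristics that meet at some time coincide at all later times.*

Both theorems are local, so they hold on manifolds. Combined with the existence and stability theorems of [11], Theorem B gives a continuous semiflow for every weak KAM solution of a $C^3$ Tonelli Hamiltonian on a closed manifold of dimension at most three.

Say that $u$ *branches* at a point $X_0$ if the following hold.

1. Two $C^1$ strict characteristics start at $X_0$ and are disjoint for small positive times.
2. All strict characteristics issued from some nonempty open set pass through $X_0$.
3. No choice of a strict characteristic from each point near $X_0$ depends continuously on that point.

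**Theorem C (branching).**

(a) *Let $n\ge3$, and let $H\in C^\infty(\mathbb R^n)$ be superlinear with $H_{pp}>0$. If $H$ is not a quadratic polynomial, there is an initial datum in $C_c^\infty(\mathbb R^n)$ for which the viscosity solution of $u_t+H(D_xu)=0$ branches.*

(b) *Let $n\ge4$, and let $\mathcal H(p)$ be as in (E) and $C^\infty$ for $p\neq0$. If $\{\mathcal H=1\}$ is not an ellipsoid, there is a bounded convex $C^\infty$ domain $\Omega$ for which the viscosity solution of $\mathcal H(Du)=1$ in $\Omega$, $u=0$ on $\partial\Omega$, branches.*

(c) *On a torus of any dimension $n\ge4$ there is a $C^\infty$ Tonelli Hamiltonian with a weak KAM solution that branches.*

Thus a smooth Tonelli Hamiltonian $H(p)$ has unique strict characteristics for all smooth data **if and only if $n\le2$ or $H$ is quadratic**.

The last result concerns gradient flows in normed spaces [4]. Ohta and Sturm [18] showed that these need not be contractive. We know of no earlier result that decides uniqueness for smooth strongly convex norms.

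**Theorem D.** *Let $\|\cdot\|$ be a norm on $\mathbb R^n$, $n\ge3$, whose square is $C^\infty$ with positive definite Hessian away from $0$. Let $\Phi=\frac12\|\cdot\|_*^2$. The gradient flow $\dot X\in D\Phi(-\partial E(X))$ has unique forward solutions for all convex $E:\mathbb R^n\to\mathbb R$ if and only if the norm comes from an inner product.*

**On the hypotheses.** Theorems A and B fail for the rough coefficients allowed in [7]. Each of the following functions solves, near $0\in\mathbb R^2$, an equation $|Du|=f(x)$ with $f$ positive and Lipschitz.

* For $u=x_1-\max(-x_1,0)^3|x_2|$, the singularity along the $x_1$-axis disappears at the origin.
* For $u=x_1+|x_2|^{3/2}$, characteristics split along that axis.

We do not treat Hamiltonians that are only $C^2$.

## 2. Persistence

We work near a fixed compact set. The positive constants $c,C$ may change from line to line.

We use standard facts from [14, Chapter 3]. The map $D^+u$ is locally bounded and has closed graph. The set $D^+u(X)$ is the convex hull of the set $D^*u(X)$ of limits of gradients, on which $F(X,\cdot)=0$. For some $\Lambda$ and all nearby $X,Y$,
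$$u(Y)\le u(X)+P\cdot(Y-X)+\Lambda|Y-X|^2\qquad(P\in D^+u(X)). \tag{2.1}$$
The closed graph property makes $e$ upper semicontinuous.

Under (T) or (E), $H$ is locally $C^{1,1}$ and locally uniformly convex in $p$. Write $P^\#=\sum_{i=1}^{n+2}\lambda_iP_i$ as a convex combination of points $P_i\in D^*u$. Then
$$e=\sum\lambda_iH(X,p_i)-H(X,p^\#)\le C\sum\lambda_i|p_i-p^\#|^2. \tag{2.2}$$
Evaluating $F$ at midpoints of pairs in $D^*u$ gives a lower bound for $e$. Hence
$$c\,e\le(\operatorname{diam}D^+u)^2\le C\,e. \tag{2.3}$$

Along any Lipschitz curve, (2.1) applied on both sides of a time $t$ gives, for a.e. $t$,
$$\tfrac d{dt}u(X(t))=P\cdot\dot X(t)\quad\text{for all }P\in D^+u(X(t)). \tag{2.4}$$
If $\dot X=F_P(X,P)$ with $P\in D^+u$, it follows that $F_P(X,P)$ is orthogonal to $D^+u-P$. By convexity, $P=P^\#$. So (1.1) is equivalent to the usual definition, $\dot X=F_P(X,P^\#(X))$ a.e.

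Along a strict characteristic we write $P(t)=P^\#(X(t))$, $e(t)=e(X(t))$ and $V(t)=F_P(X(t),P(t))$.

**Lemma 1.** *There are $\delta,C>0$ with the following property. For $X_0=(t_0,x_0)\in\mathcal K$ and $P_1,\dots,P_{n+2}\in D^*u(X_0)$, there are $C^2$ functions $W_i$ on $B(X_0,\delta)$ such that:*

(a) *$W_i(X_0)=u(X_0)$, $DW_i(X_0)=P_i$, and $W_i\ge u$ where $t\ge t_0$;*

(b) *$|D^2W_i|\le C$ and $|D^2(W_i-W_j)|\le C\sqrt{e(X_0)}$;*

(c) *for every convex combination $W=\sum\lambda_iW_i$, the function $F(X,DW(X))$ has Lipschitz constant at most $Ce(X_0)$.*

*Proof.* Fix a small $\varepsilon_0>0$. If $e(X_0)\ge\varepsilon_0$, the paraboloids in (2.1) have these properties.

Suppose $e(X_0)<\varepsilon_0$. In case (E), (2.3) keeps the convex hull of the $p_i$ away from $0$, so $H$ is $C^3$ in the region used below. For $p$ in this convex hull, let $W(p;\cdot)$ be the local classical solution with
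$$W(p;t_0,x)=u(X_0)+p\cdot(x-x_0)+\Lambda|x-x_0|^2 .$$
The Hamiltonian flow is $C^2$. By the method of characteristics, $W(p;\cdot)$ exists on a ball of uniform radius, and $D_XW$ is $C^2$ in $(p,X)$ with uniform bounds.

Put $W_i=W(p_i;\cdot)$. Then $DW_i(X_0)=P_i$, and (2.3) gives
$$\|DW_i-DW_j\|_{C^1}\le C\sqrt{e(X_0)}.$$
This proves (b).

By convexity, $(u-W_i)_t+H_p(X,D_xW_i)\cdot D_x(u-W_i)\le0$ a.e. So $u-W_i$ is nonincreasing along the characteristics of $W_i$. It is nonpositive at $t=t_0$ by (2.1). This gives (a) on a smaller ball.

Finally, with $\xi_i=D_xW_i-D_xW$,
$$-F(X,DW)=\sum\lambda_i\int_0^1(1-\theta)\,H_{pp}(X,D_xW+\theta\xi_i)[\xi_i,\xi_i]\,d\theta .$$
Since $\|\xi_i\|_{C^1}\le C\sqrt{e(X_0)}$, (c) follows. ∎

The next proposition contains Theorem A. Estimating a quantity like $e$ along the curve is the strategy of [3, 13] in the quadratic case. Inequality (2.5) is a form of the energy–dissipation inequality used in [11].

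**Proposition 2.** *There are $\kappa,c,C>0$ such that, along every strict characteristic in $\mathcal K$, the function $R(t)=(\exp(\kappa t)e(t))^{1/2}$ has the following properties, for $0<s\le c$.*

(i) *$R$ is nondecreasing, and $R$ and $P$ are right-continuous.*

(ii) $\frac1s\int_t^{t+s}|p(\sigma)-p(t)|^2d\sigma\le C(R(t+s)+s)^2$.

(iii) *If $R(t)>0$, there is a unit vector $\nu$, independent of $s$, such that $\nu\cdot V(t)=0$, $P(t)\pm cR(t)\nu\in D^+u(X(t))$, and*
$$|\nu\cdot(X(t+s)-X(t))|\le Cs\,\big(R(t+s)-R(t)+s\big).$$

*Proof.* Write $P(t)=\sum\lambda_iP_i$, and let $W=\sum\lambda_iW_i$ come from Lemma 1 at $X(t)$. By (2.4) and convexity, for a.e. $\sigma$,
$$\tfrac d{d\sigma}(W-u)(X(\sigma))=(DW-P)\cdot F_P(X,P)\le F(X,DW)+e(\sigma)-c|D_xW-p|^2 .$$
Lemma 1(c) gives $F(X,DW)\le-e(t)+Ce(t)(\sigma-t)$. Therefore
$$(W-u)(X(t+s))+c\int_t^{t+s}|D_xW-p|^2\,d\sigma\le\int_t^{t+s}(e(\sigma)-e(t))\,d\sigma+C_1e(t)s^2. \tag{2.5}$$
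Both terms on the left are nonnegative.

(i) Take $\kappa=2C_1+1$. Suppose $R(t_1)>R(t_2)$ with $t_1<t_2$. Since $R$ is upper semicontinuous, it attains its positive maximum over $[t_1,t_2]$ at some $t<t_2$. Then $e(\sigma)\le e(t)\exp(-\kappa(\sigma-t))$ for $\sigma\in[t,t_2]$. The right side of (2.5) is at most $e(t)s^2(-\frac12+O(s))$, which is negative for small $s$. This is a contradiction.

A nondecreasing upper semicontinuous function is right-continuous. Hence every limit point of $P(\sigma)$ as $\sigma\downarrow t$ minimizes $F$ on $D^+u(X(t))$, and so equals $P(t)$.

(ii) This follows from (2.5), (i) and the bound $|D_xW(X(\sigma))-p(t)|\le Cs$.

(iii) By (2.2) and (2.3), $e\le C\sqrt e\sum\lambda_i|P_i-P(t)|$. After relabelling, the vector $Z=\lambda_1(P_1-P(t))$ therefore has $|Z|\ge cR(t)$. Put $\nu=Z/|Z|$.

The two functions $W\pm\lambda_1(W_1-W)$ are convex combinations of the $W_i$. Hence $P(t)\pm Z\in D^+u(X(t))$, and minimality of $P(t)$ gives $Z\cdot V(t)=0$. Both functions lie above $u$ at $X(t+s)$, so $|\lambda_1(W_1-W)|\le W-u$ there. Lemma 1(b) and (2.5) now give
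$$|Z\cdot(X(t+s)-X(t))|\le Cs\big(R(t+s)^2-R(t)^2\big)+CR(t)s^2 .$$
If $R(t+s)\le2R(t)$, divide by $|Z|$ to conclude. Otherwise $R(t+s)\le2(R(t+s)-R(t))$. The claim then follows from $\nu\cdot V(t)=0$ and (ii), which gives
$$|X(t+s)-X(t)-sV(t)|\le Cs(R(t+s)+s).\qquad∎$$

## 3. Uniqueness: proof of Theorem B

If $H$ is quadratic, the difference $z$ of two characteristics satisfies
$$\tfrac12\tfrac d{dt}H_{pp}^{-1}[z,z]=(p_1-p_2)\cdot z\le2\Lambda|z|^2,$$
and uniqueness follows. In general the metric $H_{pp}^{-1}$ changes with the momentum, whose variation must be controlled. We control one component of the momentum by the dissipation $-(p_1-p_2)\cdot z$, and another by the Rankine–Hugoniot type estimate (iii). In the plane, two components suffice.

### Reduction

It is enough to show that two strict characteristics leaving $X_0$ at time $0$ agree for a short time. Let $P_0=P^\#(X_0)$.

First suppose the problem is stationary and $H_p(x_0,p_0)=0$. Then $|H_p(x,p_0)|\le C|x-x_0|$, and uniform convexity gives
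$$(p-p_0)\cdot\dot x\ge c|\dot x|^2-C|x-x_0|^2.$$
Integrating and using (2.4) and (2.1), we get
$$\int_0^t|\dot x|^2\le C\sup_{[0,t]}|x-x_0|^2\le Ct\int_0^t|\dot x|^2.$$
So the curve is constant.

Next suppose the problem is stationary and $H_p(x_0,p_0)\neq0$. Discard the time variable, put $F=H$, and rotate so that the first component of $H_p(x_0,p_0)$ is positive. Rename the space variables $X=(t,x)$ and the momenta $P=(q,p)$. By right-continuity of $P$, both curves can be reparametrized by the coordinate $t$ for a short time. This change is bi-Lipschitz, so (i)–(iii) remain true. If the reparametrized curves agree, so do the original ones, because the original time is $\int dt/F_q(X,P^\#(X))$.

In this case, and also in the non-stationary case, we now have $x\in\mathbb R^m$ with $m\le2$. Near $(X_0,P_0)$ the function $F$ is $C^3$, and the equation $F(X,P)=-e$ can be solved as
$$q=-h(X,p,e),\qquad h\in C^3,\quad h_e>0,\quad h_{pp}>0 .$$
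The two curves $X_j=(t,x_j)$ satisfy $\dot x_j=v_j:=h_p(X_j,p_j,e_j)$.

Put $z=x_1-x_2$ and, for $t\le t'$,
$$\beta_{ij}(t,t')=u(X_i(t))+P_i(t)\cdot(X_j(t')-X_i(t))-u(X_j(t')).$$
Define the dissipation
$$\Delta(t)=-(p_1-p_2)\cdot z+2\Lambda|z|^2 .$$
It is the sum of $\beta_{12}(t,t)+\Lambda|z|^2$ and $\beta_{21}(t,t)+\Lambda|z|^2$, both of which are nonnegative by (2.1).

### Time windows

We will fix a small $\eta\in(0,\frac14]$ and then a large $K\ge1$. **The constants $c,C$ below do not depend on $K$.** By right-continuity, $K|\dot z|\le\eta/3$ on $[0,T]$ for all small $T$.

Suppose $z(T)\ne0$ for such a $T$, and let $t_*$ be the last zero of $z$ before $T$. Define
$$t_0=T,\qquad\rho_k=|z(t_k)|,\qquad s_k=K\rho_k,\qquad t_{k+1}=t_k-s_k .$$
Since $s_k\le\frac\eta3(t_k-t_*)$, the $t_k$ stay above $t_*$. They converge to a zero of $z$, so $t_k\downarrow t_*$ and $\rho_k\to0$.

Let $I_k=[t_{k+1},t_k]$ and $J_k=I_k\cup I_{k+1}$. On $J_k$ we have $|z-z(t_k)|\le\eta\rho_k$. Let $\omega_k$ be the increment of $t+R_1(t)+R_2(t)$ over $J_k$. Then
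$$s_k\le\omega_k,\qquad\operatorname{osc}_{J_k}e_j\le C\omega_k,\qquad\sum_k\omega_k<\infty .$$
Let $\bar p_k$, $\bar v_k$ and $\rho_kd_k$ denote the averages over $I_k$ of $p_1$, $v_1$ and $\Delta$, respectively.

### Step 1: quadratic estimates

For $t\le t'$ in $J_k$, (2.4) and convexity of $h$ in $p$ give
$$\begin{aligned}\partial_{t'}\beta_{ij}&=(P_i(t)-P_j(t'))\cdot(1,v_j(t'))\\
&\le h(X_j(t'),p_i(t),e_j(t'))-h(X_i(t),p_i(t),e_i(t))-c|p_i(t)-p_j(t')|^2\\
&\le\theta\,(e_j(t)-e_i(t))+C\omega_k-c|p_i(t)-p_j(t')|^2,\end{aligned}$$
where $\theta=\theta_{ij}(t)\in[c,C]$. Integrate, and use (2.1) for a lower bound:
$$-Cs_k\omega_k\le\beta_{ij}(t,t_k)\le\beta_{ij}(t,t)+\theta(t_k-t)(e_j(t)-e_i(t))+Cs_k\omega_k-c\int_t^{t_k}|p_i(t)-p_j|^2. \tag{3.1}$$

Let $t\in I_{k+1}$. Taking $i=j$ gives
$$\frac1{s_k}\int_{I_k}|p_j-p_j(t)|^2\le C\omega_k. \tag{3.2}$$
Taking $i\ne j$ with $e_i(t)\ge e_j(t)$, and using (3.2), gives
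$$|p_1(t)-p_2(t)|^2+|e_1(t)-e_2(t)|\le C(\Delta(t)/s_k+\omega_k). \tag{3.3}$$

The next two steps prove the linear estimate
$$|p_1(t)-\bar p_k|\le C\mu_k(t),\qquad\mu_k(t):=\frac{\Delta(t)}{\rho_k}+d_k+d_{k+1}+K\omega_k,\qquad t\in I_{k+1}. \tag{3.4}$$

### Step 2: the component along $z$

Averaging (3.3) shows that $|e_1-e_2|\le C(\rho_kd_{k+1}/s_k+\omega_k)$ throughout $J_k$. So (3.1) gives, for $t\in J_k$ and $j=1,2$,
$$|\beta_{1j}(t,t_k)|\le C(\Delta(t)+\rho_kd_{k+1}+s_k\omega_k).$$
Now $\beta_{11}(t,t_k)-\beta_{12}(t,t_k)$ equals $p_1(t)\cdot z(t_k)$ plus a term independent of $t$. Subtracting its average over $I_k$, we obtain
$$|(p_1(t)-\bar p_k)\cdot\hat z_k|\le C\mu_k(t),\qquad\hat z_k=z(t_k)/\rho_k. \tag{3.5}$$

### Step 3: the other component

Fix $t\in I_{k+1}$. If $R_1(t)>0$, take $\nu=(\nu_0,a)$ from (iii). Since $\nu_0=-a\cdot v_1(t)$, we may normalize $|a|=1$, changing only the constants. Applying (2.1) to the supergradients $P_1(t)\pm cR_1(t)\nu$ gives
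$$cR_1(t)\,|a\cdot z(t)|\le\Delta(t).$$

*Case 1: $R_1(t)=0$, or $|a\cdot z(t)|\ge\eta\rho_k$.* Then $R_1(t)\le C\Delta(t)/\rho_k$. By (ii),
$$|p_1(t)-\bar p_k|\le C(R_1(t_k)+s_k)\le C(R_1(t)+\omega_k),$$
which proves (3.4).

*Case 2: $R_1(t)>0$ and $|a\cdot z(t)|<\eta\rho_k$.* Then $|a\cdot\hat z_k|\le2\eta$, which forces $m=2$. Apply (iii) with the end times $t_k$ and $t_{k+1}$, and subtract. This gives
$$|a\cdot(\bar v_k-v_1(t))|\le C\omega_k.$$
Let $G=h_{pp}(X_1(t),p_1(t),e_1(t))$. Taylor's formula and (3.2) give $\bar v_k-v_1(t)=G(\bar p_k-p_1(t))+O(\omega_k)$. Hence
$$|Ga\cdot(p_1(t)-\bar p_k)|\le C\omega_k. \tag{3.6}$$
We have $Ga\cdot a\ge c$, and $\hat z_k$ is almost orthogonal to $a$. So $|\det(Ga,\hat z_k)|\ge c$, provided $\eta$ is small in terms of $h$ alone. Fix such an $\eta$. Then (3.5) and (3.6) prove (3.4).

### Step 4: summation

Let $A_k=h_{pp}(X_1(t_k),\bar p_k,e_1(t_k))^{-1}$. Averaging (3.4) over $I_{k+1}$ gives
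$$|A_k-A_{k+1}|\le C(d_k+d_{k+1}+K\omega_k). \tag{3.7}$$
On $I_{k+1}$, Taylor's formula, (3.2) and (3.3) give
$$|A_k\dot z-(p_1-p_2)|\le C\big(|p_1-p_2|^2+|p_1-\bar p_k|^2+|e_1-e_2|+\omega_k\big)\le C(\Delta/s_k+\omega_k).$$
Therefore, for large $K$,
$$\tfrac12\tfrac d{dt}A_k[z,z]\le-(1-C/K)\Delta+C\rho_k\omega_k\le-\tfrac12\Delta+C\rho_k\omega_k .$$
Divide by $A_k[z,z]$, which is comparable to $\rho_k^2$, integrate over $I_{k+1}$, and use (3.7). For $\ell_k=\log A_k[z(t_{k+1}),z(t_{k+1})]$ we obtain
$$\ell_k-\ell_{k+1}\le-cKd_{k+1}+C(d_k+d_{k+1})+CK\omega_k .$$
Choose $K$ with $cK\ge2C$ and sum. Then, for all $k$,
$$\ell_0-\ell_k\le Cd_0+CK\sum_j\omega_j<\infty .$$
But $\ell_k\to-\infty$, because $\rho_k\to0$. This contradiction proves Theorem B. ∎

## 4. The branching construction

Let $\Phi$ be $C^\infty$ near $P_0\in\mathbb R^{1+m}$, with $m\ge2$. Suppose that $V_0=D\Phi(P_0)\ne0$ and that $D^2\Phi(P_0)$ is positive definite on $V_0^\perp$. Call $P_0$ a *Pick point* if there is $w\in\mathbb C^{1+m}$ such that, at $P_0$,
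$$D\Phi[w]=0,\qquad D^2\Phi[w,w]=0,\qquad D^3\Phi[w,w,w]\ne0. \tag{4.1}$$
The derivatives are extended complex-multilinearly.

After an affine change of $P=(q,p)$ and subtraction of a constant, we may assume that $P_0=0$, $\Phi(0)=0$, $V_0=(1,0)$ and $\Phi_{pp}(0)=I$. Solve $\Phi(q,p)=-s$ as $q=-h(p,s)$. Then $(p,s)$ are smooth coordinates near $0$, and at the origin
$$h=0,\qquad h_p=0,\qquad h_s=1,\qquad h_{pp}=I .$$
Differentiating $\Phi(-h(p,0),p)=0$ three times shows that
$$h_{ppp}(0)[w,w,w]=D^3\Phi(0)[w,w,w]\qquad\text{for }w\in\mathbb C^m\text{ with }w\cdot w=0.$$
By the Nullstellensatz, $P_0$ is thus a Pick point exactly when the cubic $h_{ppp}(0)[p,p,p]$ is not divisible by $|p|^2$. This says that the Fubini–Pick form of the level set, which is proportional to the trace-free part of this cubic, is nonzero at $P_0$.

We use the following classical result [17, Chapter II, §4].

**Maschke–Pick–Berwald theorem.** *A connected smooth hypersurface of dimension at least two, with definite second fundamental form and identically vanishing Fubini–Pick form, is contained in a quadric.*

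So a connected strongly convex level set that is not contained in a quadric has a Pick point.

**Proposition 3.** *Let $P_0$ be a Pick point. There are a neighbourhood $\mathcal U$ of $P_0$, a function $\psi\in C^\infty(\mathcal U)$, and continuous curves $X^\pm,P^\pm$ on some $[0,\varepsilon]$, smooth for $s>0$, such that:*

(a) *$\psi(P_0)=0$ and $\psi>0$ elsewhere;*

(b) *$X^\pm(0)=0$, $P^\pm(0)=P_0$, and the arcs $X^+$ and $X^-$ meet only at $0$;*

(c) *for $s>0$, $dX^\pm/ds$ is a positive multiple of $D\Phi(P^\pm(s))$;*

(d) *for $s>0$, the function $P\mapsto P\cdot X^\pm(s)+\psi(P)$ attains its minimum on $\mathcal U$ only at $P^\pm(s)$, and this minimum is nondegenerate.*

The idea is to let the momentum run around infinitely many shrinking loops. The separation $z$ of the two curves contracts at every instant in the current metric $h_{pp}^{-1}$. But the metric changes along each loop, and this produces a net expansion.

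*Proof.* The statement is invariant under affine changes of $P$, with the dual linear change of $X$. So we use the coordinates above, with $w=\mathbf e_1+i\mathbf e_2$. We shrink $\varepsilon$ whenever needed.

**Step 1: the loops.** Let $\mathbf t(\theta)=\cos\theta\,\mathbf e_1+\sin\theta\,\mathbf e_2$ and $\mathbf n=d\mathbf t/d\theta$. The function
$$g(\theta)=h_{ppp}(0)[\mathbf t,\mathbf n,\mathbf n]$$
is a trigonometric polynomial with frequencies $\pm1,\pm3$. Its coefficient of $\exp(-3i\theta)$ is $-\frac18h_{ppp}(0)[w,w,w]\ne0$. Let $g_3$ be its part with frequencies $\pm3$. Then $g_3\mathbf t$ has mean zero, while $gg_3$ has a positive mean, which we call $4b$.

From now on, functions of $\theta$ are evaluated at $\theta=s^{-6}$, and primes denote $d/ds$. If $f$ is periodic with mean zero, integration by parts gives
$$\int_0^s\sigma^{-3}f(\sigma^{-6})\,d\sigma=O(s^4).$$
So we can define a curve $\pi$ by
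$$\pi'=-s^{-3}g_3\mathbf t,\qquad\pi(0)=0,$$
and it satisfies $\pi=O(s^4)$. Treating the cases $s\ge\sigma/2$ and $s<\sigma/2$ separately, we get
$$|\pi(\sigma)-\pi(s)|^2\le C\sigma(\sigma-s)\qquad(0<s<\sigma). \tag{4.2}$$

Let $A(s)=h_{pp}(\pi(s),s)^{-1}=I+O(s)$. Then $A'[\mathbf n,\mathbf n]=s^{-3}gg_3+O(s^{-2})$. Choose $\lambda$ with
$$\lambda'=\frac{A'[\mathbf n,\mathbf n]}{2A[\mathbf n,\mathbf n]}-1 .$$
Separating the mean of $gg_3$, we find
$$\lambda=\lambda_0+O(1),\qquad\lambda_0'=2bs^{-3}+O(s^{-2}),\qquad\text{so}\quad\lambda=-bs^{-2}+O(s^{-1}). \tag{4.3}$$
Put $\tilde z=\mathbf n/A[\mathbf n,\mathbf n]^{1/2}$ and $z=\exp(\lambda)\tilde z$. Then $z(0+)=0$, and $z\ne0$ for $s>0$. From $\mathbf n\perp\mathbf t$ and by differentiating $A[z,z]=\exp(2\lambda)$, we get
$$z\cdot\pi'=0,\qquad A[z,z']=-\exp(2\lambda). \tag{4.4}$$

**Step 2: scales.** Let $\mathcal M$ be the class of smooth functions on $(0,\varepsilon]$ whose derivatives of each order $j\ge0$ are $O(s^{-N_j})$ for some $N_j$. It is closed under sums, products, derivatives and primitives. It is also closed under composition with smooth maps on compact sets, and under inversion of functions with $|f|\ge cs^N$. In particular $\pi,A,\lambda,\tilde z\in\mathcal M$. Put
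$$\tau=\exp(-1/s),\qquad\zeta=\exp(\lambda)/\tau .$$
By (4.3), all elements of $\tau\mathcal M$ and $\zeta\mathcal M$ are *flat*: they and all their derivatives are $O(s^N)$ for every $N$. Moreover, for each integer $k\ge0$,
$$f(0+)=0,\quad f'\in\tau\zeta^k\mathcal M\quad\Longrightarrow\quad f\in\tau\zeta^k\mathcal M. \tag{4.5}$$
Indeed, (4.3) shows that $\tau\zeta^ks^{-N}$ is comparable to an increasing function near $0$. So $f_1=f/(\tau\zeta^k)$ has polynomial growth. Its derivatives are bounded inductively from an equation $f_1'=m_1+m_2f_1$ with $m_1,m_2\in\mathcal M$.

**Step 3: the curves.** By the implicit function theorem, define a small vector $y(s)$ by
$$\tfrac12\big(h_p(\pi+y,s)-h_p(\pi-y,s)\big)=z'/\tau'. \tag{4.6}$$
The right side lies in $\zeta\mathcal M$, so $y-Az'/\tau'\in\zeta^2\mathcal M$. Thus $y=\zeta\tilde y$ with $\tilde y\in\mathcal M$, and (4.4) gives
$$\tilde y\cdot\tilde z=-s^2+\text{flat}.$$
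In particular $|\tilde y|\ge cs^2$. Define
$$S=\tau\Big(I-\frac{\tilde y\otimes\tilde y}{|\tilde y|^2}+\frac{\tilde z\otimes\tilde z}{|\tilde y\cdot\tilde z|}\Big).$$
The matrix $S/\tau$ lies in $\mathcal M$, is nonnegative, and has determinant $|\tilde y\cdot\tilde z|/|\tilde y|^2$. Hence
$$Sy=-z,\qquad S\ge\tau s^{N}I\quad\text{for some }N. \tag{4.7}$$

Set $p^0=\pi$ and $p^\pm=\pi\pm y$. For $\iota\in\{0,+,-\}$, define
$$P^\iota=(-h(p^\iota,s),p^\iota),\qquad X^\iota=\int_0^s\tau'\,(1,h_p(p^\iota,\sigma))\,d\sigma,\qquad U^\iota=\int_0^sP^\iota\cdot dX^\iota .$$
Let $\bar X=\frac12(X^++X^-)$ and $\bar U=\frac12(U^++U^-)$. The first coordinate of each $X^\iota$ is $\tau$, and (4.6) gives $X^\pm=\bar X\pm(0,z)$. This proves (b). Since $D\Phi=\Phi_q(1,h_p)$, (c) holds as well.

By (4.5), $X^\iota$ and $U^\iota$ lie in $\tau\mathcal M$, while $X^\pm-X^0$ and $U^\pm-U^0$ lie in $\tau\zeta\mathcal M$.

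Put $\mu=\frac12(U^+-U^-)-\pi\cdot z$. Using $z\cdot\pi'=0$, we compute
$$\mu'=\tfrac12\tau'\Big[y\cdot\big(h_p(p^+,s)+h_p(p^-,s)\big)-h(p^+,s)+h(p^-,s)\Big].$$
The bracket is a smooth function of $(\pi,s,y)$ that vanishes to third order at $y=0$. So $\mu\in\tau\zeta^3\mathcal M$.

**Step 4: $\psi$ near the curves.** Write $P=(-h(p,s),p)$, $\xi=p-\pi(s)$ and $\varphi(r)=\frac12(3r-r^3)$. For $s>0$ define
$$\psi_1(p,s)=\bar U-P\cdot\bar X-\tfrac12y\cdot z+\tfrac12S[\xi,\xi]+\mu\,\varphi\big(\xi\cdot y/|y|^2\big).$$
Fix $s_1\in[0,\varepsilon]$ and let
$$f^\pm(p,s)=\psi_1(p,s)+P\cdot X^\pm(s_1)-U^\pm(s_1).$$
Since $Sy=-z$, $\varphi(\pm1)=\pm1$ and $\varphi'(\pm1)=0$, we have
$$\psi_1(p^\pm(s),s)=U^\pm(s)-P^\pm(s)\cdot X^\pm(s),\qquad\partial_pf^\pm(p^\pm(s_1),s_1)=0 .$$
By the first identity, the derivative of $f^\pm$ along the curve $P^\pm(s)$ is $(P^\pm)'(s)\cdot(X^\pm(s_1)-X^\pm(s))$. This vanishes at $s=s_1$. Thus, for $s_1>0$, **$P^\pm(s_1)$ is a critical point of $f^\pm$, with value $0$.**

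We claim that $f^\pm>0$ at every other point of a tube
$$\mathcal T=\{0<s\le\varepsilon,\ |\xi|\le s^{N_1}\}.$$
By Step 3,
$$\psi_1=U^0-P\cdot X^0+Q+r_0+r_1\cdot p,\qquad Q=\tfrac12S[\xi,\xi]-\tfrac12\mu\frac{(\xi\cdot y)^3}{|y|^6},$$
where $r_0,r_1\in\tau\zeta\mathcal M$ and the coefficients of $Q$ lie in $\tau\mathcal M$. By (4.7) we can choose $N_0$, and then $N_1>N_0+2$, so that $Q\ge2\tau s^{N_0}|\xi|^2$ on $\mathcal T$.

The main part of $f^\pm$ is
$$\begin{aligned}f^0&=Q+U^0(s)-U^0(s_1)+P\cdot(X^0(s_1)-X^0(s))\\&=Q+\int_s^{s_1}\tau'(\sigma)\big[h(p,\sigma)-h(p,s)-B(\sigma)\big]d\sigma,\end{aligned}$$
where
$$B(\sigma)=h(p,\sigma)-h(\pi(\sigma),\sigma)-h_p(\pi(\sigma),\sigma)\cdot(p-\pi(\sigma)).$$
Near the origin we have $h_s\ge\frac34$ and $0\le B(\sigma)\le|p-\pi(\sigma)|^2$.

If $s\ge s_1$, the integral is at least $\frac34\int_{s_1}^s\tau'(\sigma)(s-\sigma)\,d\sigma$.

If $s<s_1$, (4.2) shows that the bracket is at least $\frac12(\sigma-s)-2|\xi|^2$. This is at least $\frac14(\sigma-s)$ unless $\sigma-s\le8|\xi|^2$. The loss from that range is at most $C\tau(s)s^{-2}|\xi|^4\le\tau(s)s^{N_0}|\xi|^2$.

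In both cases, on $\mathcal T$,
$$f^0\ge\tau(s)s^{N_0}|\xi|^2+\tfrac14\Big|\int_s^{s_1}\tau'(\sigma)|\sigma-s|\,d\sigma\Big|. \tag{4.8}$$

Let $\bar s=\max(s,s_1)$. For every $N$ we have $|f^\pm-f^0|\le C_N\tau(\bar s)\bar s^N$. We consider two regions.

*Region $|s-s_1|\ge\bar s^2$.* Restricting the integral in (4.8) to $[\bar s-\bar s^2,\bar s]$ gives $f^0\ge c\tau(\bar s)\bar s^2$. So $f^\pm>0$. This covers the case $s_1=0$, and hence $\psi_1>0$ on $\mathcal T$.

*Region $|s-s_1|\le\bar s^2$.* Here $s$ is comparable to $s_1$, and $\tau(s)$ is comparable to $\tau_1=\tau(s_1)$. Let $r$ be the distance from $(p,s)$ to $(\pi(s_1),s_1)$. Since $\pi'=O(s^{-3})$, (4.8) gives $f^0\ge\tau_1s_1^{N_2}r^2$ for some $N_2$. Also $f^0=0$ at $r=0$, so the Hessian of $f^0$ there is at least $2\tau_1s_1^{N_2}I$.

In this region the third derivatives of $f^0$ are $O(\tau_1s_1^{-N})$ for some $N$, and the $C^2$ norm of $f^\pm-f^0$ is $O(\tau_1s_1^N)$ for every $N$. So, for $N_3$ large, $f^\pm$ has positive definite Hessian on the ball $r\le s_1^{N_3}$. This ball lies in $\mathcal T$ and contains the critical point $(p^\pm(s_1),s_1)$. Outside the ball, $f^0\ge\tau_1s_1^{N_2+2N_3}$, so $f^\pm>0$.

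This proves the claim, and shows that the minimum is nondegenerate.

**Step 5: smooth extension.** Let $\psi_2(P)=\exp(-|P|^{-1/2})$, with $\psi_2(0)=0$. Since $P^\pm\cdot(1,h_p(p^\pm,\sigma))=-\sigma+O(\sigma^2)$, we have
$$U^\pm(s_1)-P\cdot X^\pm(s_1)\le\int_0^{s_1}\tau'(\sigma)\big(2|P|-\tfrac\sigma2\big)d\sigma\le2|P|\,\tau(4|P|).$$
Hence $\psi_2(P)+P\cdot X^\pm(s_1)-U^\pm(s_1)>0$ for all small $P$, unless $P=0$ and $s_1=0$.

Take a cutoff $0\le\chi\le1$, compactly supported in the open unit ball and equal to $1$ on the ball of radius $\frac12$. On a small ball $\mathcal U$ about $0$, put
$$\psi=\psi_2+\chi(\xi/s^{N_1})(\psi_1-\psi_2)\quad(s>0),\qquad\psi=\psi_2\quad(s\le0).$$
The added term is supported in $\mathcal T$, where $|P|$ is comparable to $s$. All its derivatives are $O(s^N)$ for every $N$. So $\psi\in C^\infty(\mathcal U)$.

At each point $\psi$ is a convex combination of $\psi_1$ and $\psi_2$, and $\psi=\psi_1$ near $P^\pm(s_1)$. Shrink $\varepsilon$ so that the curves $P^\pm$ stay in $\mathcal U$. Then (a) and (d) follow. ∎

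## 5. Proofs of Theorems C and D

### Proof of Theorem D

For an inner product, uniqueness follows from the monotonicity of $\partial E$.

Otherwise the dual unit sphere is not an ellipsoid, so $\Phi$ has a Pick point $P_0$. Take $\psi$ from Proposition 3 and a small closed ball $\mathcal B\subset\mathcal U$ about $P_0$. The function
$$E(X)=-\min_{P\in\mathcal B}\,(P\cdot X+\psi(P))$$
is convex and Lipschitz. By (a) and (d), it is differentiable at $X^\pm(s)$ for small $s\ge0$, with $DE=-P^\pm(s)$. By (c), both arcs can be reparametrized as $C^1$ solutions of $\dot X=D\Phi(-DE(X))$ starting at $0$. They are distinct by (b). ∎

### Proof of Theorem C

We place the construction inside a flat shock. In case (a), let $d=n+1$ and $F(P)=q+H(p)$. In case (b), let $d=n$ and $F(P)=\frac12(\mathcal H(P)^2-1)$, and let $X$ denote the space variable. In both cases $d\ge4$. Put $\Sigma=\{F=0\}\subset\mathbb R^d$.

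**A Pick point.** In case (a), the graph of $H$ lies in no quadric. Indeed, suppose $\alpha H^2+\ell H+Q=0$, with $\alpha$ constant, $\ell$ affine and $\deg Q\le2$, not all zero. Superlinearity forces $\alpha=0$. If $\ell$ were nonconstant, it would divide $Q$, and $H$ would be affine. So $\ell$ is a nonzero constant and $H$ is quadratic, contrary to assumption.

The level sets of $F$ are translates of $\Sigma$ in case (a) and dilates of $\Sigma$ in case (b). So $F$ has a Pick point $P_0$ with $F(P_0)<0$. In case (b) we take $\mathcal H(P_0)=\frac12$. Let $w$ be as in (4.1), and let $V_0=DF(P_0)$.

**The reduced Hamiltonian.** Since $\dim V_0^\perp\ge3$, there is a unit vector $\nu\in V_0^\perp$ with $D^2F(P_0)[\nu,w]=0$. Let $\Pi=\nu^\perp$, and let $P\mapsto\bar P$ be the orthogonal projection onto $\Pi$. Near $\bar P_0$ define
$$\Phi(\bar P)=\min_{r\in\mathbb R}F(\bar P+r\nu).$$
This function is smooth, and $D\Phi(\bar P)$ equals $DF$ at the minimizing point. Its Hessian at $\bar P_0$ is
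$$\xi\mapsto\min_rD^2F(P_0)[\xi+r\nu,\xi+r\nu],$$
which is positive definite on $\Pi\cap V_0^\perp$.

For $\xi$ in the span of $\operatorname{Re}w$ and $\operatorname{Im}w$, we have $\partial_\nu F(P_0+\xi)=O(|\xi|^2)$. Hence $\Phi(\bar P_0+\bar\xi)=F(P_0+\xi)+O(|\xi|^4)$. So $\bar P_0$ is a Pick point of $\Phi$. Proposition 3 provides $\psi$ and curves $X^\pm,P^\pm$ in $\Pi$.

**The solution.** The line $P_0+\mathbb R\nu$ meets $\Sigma$ transversally at exactly two points, $Q_1$ and $Q_2$. Choose a small closed cap $\Gamma\subset\Sigma$ on which $(P-P_0)\cdot V_0>0$. Such a cap exists because the ray $P_0+\mathbb R_+V_0$ meets $\Sigma$.

Choose $\Psi\in C^\infty(\Sigma)$, $\Psi\ge0$, such that:

* $\Psi(P)=\psi(\bar P)$ near $Q_1$ and $Q_2$;
* $\{\Psi=0\}=\Gamma\cup\{Q_1,Q_2\}$;
* in case (a), $\Psi=H(p)$ for large $|p|$.

Define, for $t<1$ in case (a) and everywhere in case (b),
$$u(X)=\min_{P\in\Sigma}\,(P\cdot X+\Psi(P)).$$
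This function is concave, and $D^+u(X)$ is the convex hull of the minimizers. So $F(Du)=0$ a.e. We check that $u$ branches at $0$.

*Property 1.* For small $s$, the minimizers at $X^\pm(s)$ are close to $\{\Psi=0\}$. The direction of $X^\pm(s)$ tends to that of $V_0$, and $Q_1\cdot V_0=P_0\cdot V_0$. So $Q_1$ gives a smaller value than any point near $\Gamma$.

By Proposition 3(d), the minimizers are therefore the two points of $\Sigma$ on the line $P^\pm(s)+\mathbb R\nu$. The segment between them is $D^+u(X^\pm(s))$. It contains the minimum point of $F$ on that line, where $DF=D\Phi(P^\pm(s))$. By Proposition 3(b) and (c), the reparametrized arcs $X^\pm$ are two $C^1$ strict characteristics that meet only at $0$.

*Property 2.* Let $P\in\Gamma$ and $r>0$. By strict convexity of $\Sigma$, the only minimizer at $X=-r\,DF(P)$ is $P$. As $P$ ranges over the interior of $\Gamma$, these points fill an open cone on which $u$ is smooth. In this cone the characteristics are the rays running into $0$.

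*Property 3.* Let $s>0$. By nondegeneracy of the two minima, $u=\min(u_1,u_2)$ near $X^\pm(s)$, with $u_1,u_2$ smooth. On $\Pi$ we have $u_1=u_2$ and $Du_1\ne Du_2$. So the singular set coincides locally with $\Pi$.

By Theorem A, a strict characteristic from $X^\pm(s)$ stays in $\Pi$. There it solves the smooth equation $\dot X=D\Phi(D(u|_\Pi))$, so it follows the arc $X^\pm$. Letting $s\downarrow0$ along the two arcs gives two different limit curves. No selection is therefore continuous at $0$.

**The initial datum in (a).** Regard $\Psi$ as a function of $p$. For large $T$, the function $TH+\Psi$ is superlinear and has positive definite Hessian. Hence
$$u_0(x)=u(-T,x)=\min_p\,(p\cdot x+TH(p)+\Psi(p))$$
is $C^\infty$ and tends to $-\infty$ as $|x|\to\infty$. Let $L$ be the Legendre transform of $H$. Exchanging two infima gives the Hopf–Lax formula
$$u(t,x)=\min_y\Big\{u_0(y)+(t+T)L\Big(\frac{x-y}{t+T}\Big)\Big\}.$$
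A minimizer is $y=x-(t+T)H_p(p)$, where $p$ is a minimizer in the definition of $u$. These points $y$ stay bounded when $-T<t\le\frac12$ and $x$ lies in a fixed large ball.

Replace $u_0$ by a smooth function $\tilde u_0\ge u_0$ that equals $u_0$ on a ball containing all these points and is constant outside a compact set. This does not change the solution in the region used above. Subtracting the constant and translating time proves (a).

**The domain in (b).** For large $T$, the 1-homogeneous function
$$P\mapsto\mathcal H(P)\big(T+\Psi(P/\mathcal H(P))\big)$$
has positive definite Hessian on $P^\perp$. It is therefore the support function of a smooth strongly convex body. This body is $-\overline\Omega$, where $\Omega=\{u>-T\}$ contains $0$. The function $u+T$ is concave, solves the equation a.e., and vanishes on $\partial\Omega$. So it is the viscosity solution, which proves (b).

**The torus in (c).** Start from an example as in (b). Let $H_0(p)$ be a smooth Tonelli Hamiltonian equal to $\frac12\mathcal H^2$ on $\{\mathcal H\ge\frac14\}$. A regularized maximum of $\frac12\mathcal H^2$ and $\delta(1+|p|^2)$, with $\delta$ small, will do.

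Embed $\overline\Omega$ in a large flat torus. Since $u$ is smooth near $\partial\Omega$, it extends to a function $\phi$ on the torus that is smooth outside a compact subset of $\Omega$. The function $\mathcal V=H_0(D\phi)$ equals $\frac12$ a.e. in $\Omega$, so it defines a smooth function on the torus.

Then $\phi$ is a semiconcave solution of $H_0(D\phi)-\mathcal V(x)=0$, hence a weak KAM solution. All the momenta $P^\#$ used in Properties 1–3 lie in $\{\mathcal H>\frac14\}$, so $\phi$ branches. ∎
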